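\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\title[Upper tail large deviations in FPP for arbitrary weights]
{Variational formulas for upper tail large deviations in first-passage percolation with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

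\begin{abstract}
Consider first-passage percolation on $\Z^d$, $d\ge2$, with i.i.d.\ weights of an arbitrary law on $[0,\infty)$. We study the probability that the passage time $\rmT(0,nx)$ exceeds $n(\mu(x)+\xi)$, where $\mu$ is the time constant. An integral test on the tail of the weights separates two regimes. If the integral converges, the speed is $n^d$, and the rate function exists, is convex, and equals a nonlinear capacity in $\R^d$. This covers Weibull tails with exponent $r>d$, for which Cosco and Nakajima conjectured the existence of the limit. If the integral diverges, the speed is $o(n^d)$, and the logarithm of the probability is given, up to an arbitrarily small change of $\xi$, by a discrete Orlicz capacity of the two endpoints. We compute the latter whenever the logarithm of the tail is regularly varying, including at the critical index $d$.
\end{abstract}

\maketitle

\section{Introduction and Main results}

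\subsection{Introduction}
Let $d\ge2$, and let $(\tau_e)$ be i.i.d.\ random variables with values in $[0,\infty)$, indexed by the nearest-neighbor edges of $\Z^d$. The \emph{first passage time} between $x,y\in\R^d$ is
\[
\rmT(x,y)=\inf_{\gamma:\lfloor x\rfloor\to\lfloor y\rfloor}\ \sum_{e\in\gamma}\tau_e,
\]
where $\gamma$ runs over lattice paths and integer parts are taken coordinatewise. We write $\rmT_V$ when the paths must stay in a set $V$.

We assume nothing about the law of $\tau_e$. Two known facts hold in this generality. First, there is a seminorm $\mu$ on $\R^d$, the \emph{time constant}, such that for all $x\in\R^d$,
\begin{equation}\label{LLN}
\rmT(0,nx)/n\to\mu(x)\quad\text{in probability};
\end{equation}
see \cite{Kes,CT}. Second, the time constants $\mu_K$ of the truncated weights $\tau_e\wedge K$ satisfy
\begin{equation}\label{trunc}
\lim_{K\to\infty}\mu_K(x)=\mu(x);
\end{equation}
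see \cite[Theorem 1.2]{GMPT}.

The subject of this paper is the upper tail
\begin{equation}\label{ULD}
\P\big(\rmT(0,nx)>(\mu(x)+\xi)n\big),\qquad \xi>0.
\end{equation}
Its logarithmic asymptotics are known for two families of laws. For bounded weights, the speed is $n^d$ and the rate function was shown to exist in \cite{BGS,V1}. For $\P(\tau_e>t)\asymp e^{-\alpha t^r}$ with $r\le d$, Cosco and Nakajima \cite{CN} expressed the rate through the discrete $r$-capacity. They conjectured that a limit at speed $n^d$ exists when $r>d$. We prove this conjecture, identify the limit, and treat all other laws as well.

\subsection{Main results}
Let $b\in[0,\infty]$ be the essential supremum of $\tau_e$. Define the nondecreasing function $\Psi:[0,\infty)\to[0,\infty]$ by
\[
\Psi(0)=0,\qquad \Psi(t)=\max\{1,-\log\P(\tau_e\ge t)\}\quad(t>0),
\]
and set, with $1/\infty=0$,
\[
H(u)=\int_1^u\Big(\frac{t}{\Psi(t)}\Big)^{\frac1{d-1}}\dd t .
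\]
The behavior of \eqref{ULD} depends on whether $H(\infty)$ is finite. It is finite for bounded weights and for Weibull tails with $r>d$, and infinite for Weibull tails with $r\le d$.

We begin with the case $H(\infty)<\infty$. Let $Q_L=\{0,\dots,L\}^d$, and let $\partial Q_L$ be the set of its vertices having a coordinate in $\{0,L\}$. For $p\in\R^d$ with $|p|_\infty<b$, let
\[
A_L(p)=\{\rmT_{Q_L}(v,w)\ge p\cdot(w-v)\text{ for all }v,w\in\partial Q_L\},
\]
\[
\sigma_L(p)=-L^{-d}\log\P(A_L(p)),\qquad \sigma(p)=\inf_{L\ge1}\sigma_L(p).
\]
Put $\sigma(p)=\infty$ if $|p|_\infty\ge b$. We call $\sigma$ the \emph{surface tension}. The associated capacity is
\begin{equation}\label{defI}
I_x(\zeta)=\inf\Big\{\int_{\R^d}\sigma(\nabla F)\ \Big|\ F\in C_c^\infty(\R^d),\ F(x)-F(0)\ge\zeta\Big\}.
\end{equation}

\begin{thm}\label{thm:A}
Suppose $H(\infty)<\infty$. For all $x\in\R^d\setminus\{0\}$ and $0<\zeta<b|x|_1$,
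\[
\lim_{n\to\infty}\frac1{n^d}\log\P\big(\rmT(0,nx)>\zeta n\big)=-I_x(\zeta).
\]
The function $I_x$ is finite and convex on $(0,b|x|_1)$, and $I_x(\zeta)>0$ if and only if $\zeta>\mu(x)$.
\end{thm}

For $\zeta>b|x|_1$, the probability is zero when $n$ is large.

Next we consider $H(\infty)=\infty$, in which case the weights are unbounded. For a function $g$ on a subset of $\Z^d$ and an edge $e=\langle v,w\rangle$, write $|\nabla g(e)|=|g(v)-g(w)|$. Let $\En(g)=\sum_e\Psi(|\nabla g(e)|)$, the sum being over the edges in the domain of $g$. The \emph{discrete $\Psi$-capacities} of one point and of two points are
\begin{align*}
\lambda(u)&=\inf\{\En(g)\mid g:\Z^d\to\R\text{ finitely supported},\ g(0)\ge u\},\\
\Lambda(u)&=\inf_{0\le s\le u}\{\lambda(s)+\lambda(u-s)\}.
\end{align*}

\begin{thm}\label{thm:B}
Suppose $H(\infty)=\infty$. For all $x\in\R^d\setminus\{0\}$ and $0<\xi_-<\xi<\xi_+$, and for $n$ large,
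\[
(1-o(1))\,\Lambda(\xi_-n)\le-\log\P\big(\rmT(0,nx)>(\mu(x)+\xi)n\big)\le\Lambda(\xi_+n)+2 .
\]
\end{thm}

To describe the size of the capacities, we introduce
\[
S(u)=\min\Big\{\sum_{k\ge0}\Psi(2^k)\rho_k^d\ \Big|\ \rho_k\in\{0,1,2,\dots\},\ \sum_{k\ge0}2^k\rho_k\ge u\Big\}
\]
and the constants
\[
\lambda_{d,r}=\inf_g\sum_{e:\,|\nabla g(e)|>0}|\nabla g(e)|^r,\qquad
\kappa_d=d\,\mathrm{Leb}\{y\in\R^d:|y|_{\frac d{d-1}}\le1\},
\]
where the infimum is over finitely supported $g$ with $g(0)=1$. Thus $\lambda_{d,r}$ is the discrete $r$-capacity of \cite{CN}. Recall that $\Psi$ is \emph{regularly varying with index $r$} if it is finite and $\Psi(st)/\Psi(t)\to s^r$ as $t\to\infty$, for each $s>0$.

\begin{thm}\label{thm:C}
The following hold as $u\to\infty$.
\begin{enumerate}
\item[(i)] If $H(\infty)=\infty$, then $\Lambda(u)\asymp\Lambda(2u)\asymp S(u)$, $\Lambda(u)\to\infty$ and $\Lambda(u)=o(u^d)$.
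\item[(ii)] If $\Psi$ is regularly varying with index $r\in[0,d)$, then $\lambda(u)\sim\lambda_{d,r}\Psi(u)$. Moreover, $\lambda_{d,r}=2d$ for $r\le1$.
\item[(iii)] If $\Psi$ is regularly varying with index $d$ and $H(\infty)=\infty$, then $\lambda(u)\sim\kappa_d\,u^dH(u)^{1-d}$.
\item[(iv)] If $\Psi(t)\sim\alpha t^r$ with $r>d$ and $\alpha>0$, then
\[
\frac{I_x(u)}{u^r}\to\alpha\inf\Big\{\int_{\R^d}\sum_{i=1}^d|\partial_iF|^r\ \Big|\ F\in C_c^\infty(\R^d),\ F(x)-F(0)\ge1\Big\}.
\]
\end{enumerate}
\end{thm}

By (i), the two bounds in Theorem~\ref{thm:B} are always of order $S(n)$. In particular, the speed is $n^d$ if and only if $H(\infty)<\infty$. For regularly varying $\Psi$, we obtain exact asymptotics at every index.

\begin{cor}\label{cor}
Let $\Psi$ be regularly varying with index $r\in[0,\infty)$. For all $x\ne0$ and $\xi>0$, the quantity $-\log\P(\rmT(0,nx)>(\mu(x)+\xi)n)$ is asymptotically equivalent to
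\[
\begin{cases}
2d\,\xi^r\,\Psi(n)&\text{if }0\le r\le1,\\
2^{1-r}\lambda_{d,r}\,\xi^r\,\Psi(n)&\text{if }1<r<d,\\
2^{1-d}\kappa_d\,\xi^d\,n^dH(n)^{1-d}&\text{if }r=d\text{ and }H(\infty)=\infty,\\
I_x(\mu(x)+\xi)\,n^d&\text{otherwise.}
\end{cases}
\]
\end{cor}

\begin{remark}
If $\Psi(t)\sim t^d(\log t)^a$, the speed is $n^d/(\log n)^{d-1-a}$ for $a<d-1$, it is $n^d/(\log\log n)^{d-1}$ for $a=d-1$, and it is $n^d$ for $a>d-1$. The index $r=0$ includes polynomial and lognormal tails.
\end{remark}

\begin{remark}
For irregular $\Psi$, we do not claim that $\xi_\pm$ can be replaced by $\xi$ in Theorem~\ref{thm:B}. We also do not study the value $\zeta=b|x|_1$, nor the order at which $I_x$ vanishes at $\mu(x)$.
\end{remark}

\subsection{Related works and discussion}
For bounded weights, Kesten \cite{Kes} showed that the speed of \eqref{ULD} is $n^d$. Chow and Zhang \cite{CZ} obtained a rate function for face-to-face passage times. Basu, Ganguly and Sly \cite{BGS} did so for point-to-point times, under boundedness and a continuity assumption on the law. Verges \cite{V1} treated general bounded laws, assuming a subcritical atom at zero in the case of the unrestricted time $\rmT(0,nx)$; see also \cite{V2} for supercritical Bernoulli percolation. The rate function in \cite{V1} is a minimum over metrics of an integral functional. Formula \eqref{defI} is instead a convex problem over scalar functions. To our knowledge, this formula and the convexity of $I_x$ are new even for bounded weights. For crossing times of a box, separate convexity is proved in \cite{V1}.

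For unbounded weights, Cranston, Gauthier and Mountford \cite{CGM} found the criterion for speed $n^d$ when $t^{-d}\Psi(t)$ is increasing. For these laws it is equivalent to $H(\infty)<\infty$. Orders of magnitude for related directed models are given by Ben-Ari \cite{BA}, and polynomial tails are studied by Ahlberg \cite{Ahl}. The first two lines of Corollary~\ref{cor} were obtained in \cite{CN} for $0<r<d$, with a restriction on the slowly varying factor at $r=1$. The third line was obtained for $\Psi(t)\sim\alpha t^d$ in \cite{CN,CNS}. Their critical constant is written as the volume of the unit sphere of $|\cdot|_{d/(d-1)}$. The measure used in the computation of \cite{CNS} is the angular measure in polar coordinates, whose total mass is $\kappa_d$.

Our proofs rest on the duality between paths and potentials, which is also used in \cite{CN}: $\rmT(0,z)\ge u$ if and only if some function $f$ with $|\nabla f(e)|\le\tau_e$ has $f(z)-f(0)\ge u$. For Theorem~\ref{thm:A}, we regard $f$ as a random surface. The construction of $\sigma$ is modeled on the cell problems of homogenization \cite{DM} and of gradient models \cite{She}; a subadditive construction for metrics appears in \cite{V1}. The condition $H(\infty)<\infty$ is Calder\'on's condition \cite{Cal} for the continuity of Orlicz--Sobolev functions, and it provides the compactness that boundedness gave in earlier work.

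For Theorem~\ref{thm:B}, we keep the scheme of \cite{CN}: find a good sphere around each endpoint, and connect the two spheres through the bulk. Two additional ingredients handle arbitrary laws. The radius of the spheres is defined from the capacity itself, which forces a lower bound on $\Psi$ at the relevant scales (Lemma~\ref{lem:sphere}). In the bulk, a potential with connected level sets and an estimate on clusters of large weights replace all moment assumptions (Lemmas~\ref{lem:potential} and~\ref{lem:heavy}).

\subsection{Notation and terminology}
\begin{itemize}
\item We fix $x\ne0$, assume $b>0$, and write $\mu=\mu(x)$ and $z=\lfloor nx\rfloor$. Constants $c,C>0$ may change from line to line and do not depend on $n$.
\item $D_R(v)=\{y\in\Z^d:|y-v|_\infty\le R\}$ and $\partial D_R(v)=\{y\in\Z^d:|y-v|_\infty=R\}$. We omit $v$ when $v=0$. We write $e\subset V$ if both ends of $e$ lie in $V$, and $\osc_Vf=\max_Vf-\min_Vf$.
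\item A function $f:V\to\R$ is \emph{admissible} if $|\nabla f(e)|\le\tau_e$ for all $e\subset V$. An example is $\rmT(0,\cdot)$. If $f$ is admissible on $\Z^d$, then $\rmT(v,w)\ge|f(v)-f(w)|$.
\item Harris' inequality states that increasing events are positively correlated.
\item Let $Z(V)=\sum_{e\subset V}\Psi(\tau_e)$, so that $\En(f)\le Z(V)$ for $f$ admissible on $V$. Since $\P(\Psi(\tau_e)\ge s)\le e^{-s}$ for $s>1$, we have $\E e^{(1-\beta)\Psi(\tau_e)}\le e/\beta$ for $0<\beta<1$. Hence
\begin{equation}\label{budget}
\P(Z(V)\ge s)\le(e/\beta)^{d|V|}e^{-(1-\beta)s}.
\end{equation}
\end{itemize}

\section{Preliminaries on the capacities}

\subsection{Oscillation bounds}
We start with a discrete form of the Lorentz space embedding of Stein \cite{St}.

\begin{lem}\label{lem:osc}
Let $f$ be a function on a cube $Q\subset\Z^m$, $m\ge1$, and let $N(t)$ be the number of edges $e\subset Q$ with $|\nabla f(e)|>t$. Then
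\[
\osc_Qf\le C(m)\int_0^\infty N(t)^{1/m}\dd t .
\]
\end{lem}

\begin{proof}
For $m=1$, the integral is the total variation of $f$. Let $m\ge2$ and $v\in Q$. Choose cubes $\{v\}=B_0\subset\dots\subset B_J=Q$, where $B_j$ has between $2^{j-1}$ and $2^j$ vertices per side. By the $\ell^1$ Poincar\'e inequality on $B_j$, the averages of $f$ on $B_{j-1}$ and $B_j$ differ by at most
\[
C2^{j(1-m)}\sum_{e\subset B_j}|\nabla f(e)|\le C\int_0^\infty2^{j(1-m)}\min\{N(t),m2^{jm}\}\dd t .
\]
The sum over $j$ of the integrands is at most $CN(t)^{1/m}$. This bounds the distance from $f(v)$ to the average of $f$ on $Q$.
\end{proof}

Now let $m=d$, and let $N_k$ be the number of edges with $2^k\le|\nabla f(e)|<2^{k+1}$. For any $k_0\ge0$, the lemma gives
\begin{equation}\label{dyadic}
\osc_Qf\le C2^{k_0}N(0)^{1/d}+C\sum_{k\ge k_0}2^kN_k^{1/d}.
\end{equation}
Put $m_k=(2^{kd}/\Psi(2^k))^{1/(d-1)}$. Since $\Psi$ is monotone, $H(\infty)<\infty$ if and only if $\sum_km_k<\infty$.

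\begin{lem}\label{lem:modulus}
Suppose $H(\infty)<\infty$. Then $\Psi(t)/t^d\to\infty$ and $\E e^{\tau_e^d}<\infty$. Moreover, for all $M,\e>0$ there is $\delta>0$ such that, for every $n$, any function $f$ on a cube of side at most $\delta n$ with $\En(f)\le Mn^d$ has oscillation at most $\e n$.
\end{lem}

\begin{proof}
The first two claims follow from $m_k\to0$ and $\E e^{\Psi(\tau_e)/2}<\infty$. We have $\sum_kN_k\Psi(2^k)\le\En(f)$, so \eqref{dyadic} and H\"older's inequality give
\[
\osc f\le C2^{k_0}\delta n+CM^{1/d}n\Big(\sum_{k\ge k_0}m_k\Big)^{\frac{d-1}d}.
\]
Take $k_0$ large and then $\delta$ small.
\end{proof}

\subsection{The surface tension}
The event $A_L(p)$ occurs if and only if some admissible function on $Q_L$ equals $v\mapsto p\cdot v$ on $\partial Q_L$. Indeed, on $A_L(p)$ one can take $w\mapsto\min_{v\in\partial Q_L}\{p\cdot v+\rmT_{Q_L}(v,w)\}$, and the converse is immediate. In particular $\sigma_L(p)<\infty$ for $|p|_\infty<b$, and $\sigma_L(0)=0$.

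We call the boxes $Lv+Q_L$, $v\in\Z^d$, \emph{tiles}. Admissible functions on tiles that agree on their common faces combine into an admissible function. By Harris' inequality, $\sigma_{kL}\le\sigma_L$ for $k\in\N$. Therefore
\begin{equation}\label{factorial}
\sigma_{m!}(p)\downarrow\sigma(p)\qquad(m\to\infty).
\end{equation}

\begin{lem}\label{lem:glue}
Let $t<b$, and let $G:\R^d\to\R$ be Lipschitz with $|\nabla G|_\infty\le t$ a.e. Give a tile the cost $L^d\sigma_L(p)$ if $G$ is affine with slope $p$ on it, and the cost $d(L+1)^d\Psi(t)$ otherwise. Let $V$ be $\Z^d$ or a box made of tiles, and let $W<\infty$ be the total cost of its tiles. With probability at least $e^{-W}$, there is an admissible $f$ on $V$ with $|f-G|\le dtL$.
\end{lem}

\begin{proof}
On a tile of the first kind, require the translate of $A_L(p)$. This gives an admissible function equal to $G$ on the boundary of the tile, which we truncate to the range of $G$ on the tile. On any other tile, require all weights to be at least $t$, and use $G$ itself. These functions agree on common faces. All the events are increasing, so Harris' inequality applies.
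\end{proof}

The next lemma shows that closeness to an affine function in $\ell^1$ costs as much as the exact boundary condition.

\begin{lem}\label{lem:free}
Let $t_0<b$ and $\delta>0$. There is $\eta>0$ such that, for all large $L$ and all $|p|_\infty\le t_0$,
\[
\P\Big(\exists f\text{ admissible on }Q_L:\ \sum_{v\in Q_L}|f(v)-p\cdot v|\le\eta L^{d+1}\Big)\le e^{-L^d(\sigma(p)-\delta)}.
\]
\end{lem}

\begin{proof}
Fix $s>0$ with $t:=t_0+s<b$. Let $h(v)=s\dist(v,\partial Q_L)$, where $\dist$ is the graph distance. For $B\subset Q_L$, let $\mathcal H_B$ be the increasing event that some admissible $f$ satisfies $|f(v)-p\cdot v|\le h(v)$ for all $v\notin B$.

Suppose that $\mathcal H_B$ occurs and that every edge touching $B$ has weight at least $t$. Let $g(v)$ be the median of the three numbers $p\cdot v-h(v)$, $f(v)$ and $p\cdot v+h(v)$. Then $g=f$ outside $B$, and $|\nabla g(e)|\le\max\{|\nabla f(e)|,t\}$ for all $e$. So $g$ is admissible. Since $g(v)=p\cdot v$ on $\partial Q_L$, the event $A_L(p)$ occurs. Harris' inequality yields
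\[
\P(\mathcal H_B)\le e^{2d\Psi(t)|B|}\,\P(A_L(p))\le e^{2d\Psi(t)|B|-L^d\sigma(p)}.
\]
If $f$ is as in the statement, then $|f(v)-p\cdot v|>h(v)$ for at most $C\sqrt\eta L^d$ vertices. Indeed, at most $C\sqrt\eta L^d$ vertices are within distance $\sqrt\eta L$ of $\partial Q_L$, and every other such vertex contributes at least $s\sqrt\eta L$ to the sum. For small $\eta$, there are at most $e^{\delta L^d/2}$ sets $B$ with $|B|\le C\sqrt\eta L^d$, and each has $2d\Psi(t)|B|\le\delta L^d/2$. A union bound concludes the proof.
\end{proof}

\begin{lem}\label{lem:convex}
The function $\sigma$ is convex, hence continuous on $\{|p|_\infty<b\}$. The function $\phi(s)=\sigma(s\mathbf e_1)$ is nondecreasing on $[0,\infty)$, and $\phi(|p|_\infty)\le\sigma(p)\le\phi(|p|_1)$. If $H(\infty)<\infty$, then $\phi(s)\ge s^d-C$.
\end{lem}

\begin{proof}
Let $p=\theta p_1+(1-\theta)p_2$, where $0<\theta<1$, $p_1\ne p_2$ and $|p_1|_\infty,|p_2|_\infty<b$. Let $h$ be the $1$-periodic function with $h(0)=0$, slope $1-\theta$ on $[0,\theta]$ and slope $-\theta$ on $[\theta,1]$. Fix $L$. For a multiple $N$ of $L$, set
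\[
G(y)=p\cdot y+\sqrt N\,h\big((p_1-p_2)\cdot y/\sqrt N\big).
\]
As $N\to\infty$, the proportions of tiles of $Q_N$ on which $G$ has slope $p_1$ and $p_2$ tend to $\theta$ and $1-\theta$. Also $|G(y)-p\cdot y|\le\sqrt N$. Comparing Lemma~\ref{lem:glue} with Lemma~\ref{lem:free} on $Q_N$ gives $\sigma(p)\le\theta\sigma_L(p_1)+(1-\theta)\sigma_L(p_2)$. Convexity follows from \eqref{factorial}.

The claims comparing $\sigma$ and $\phi$ follow from convexity, $\sigma(0)=0$, and invariance under permutations and sign changes of the coordinates.

On $A_L(s\mathbf e_1)$, each of the $(L+1)^{d-1}$ segments of $Q_L$ in direction $\mathbf e_1$ has total weight at least $sL$. By Jensen's inequality, the sum of $\tau_e^d$ along it is at least $s^dL$. The exponential Markov inequality gives $\phi(s)\ge s^d-\log\E e^{\tau_e^d}$.
\end{proof}

\subsection{The continuous capacity}
For an integer $k>|x|_\infty$, let $U_k=[-k,k]^d$ and
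\[
I_x^k(\zeta)=\inf\Big\{\int_{U_k}\sigma(\nabla F)\ \Big|\ F\in C(U_k)\cap W^{1,1}(U_k),\ F(x)-F(0)\ge\zeta\Big\}.
\]

\begin{lem}\label{lem:cutoff}
Suppose $H(\infty)<\infty$. Then $I_x$ is finite and convex, hence continuous, on $(0,b|x|_1)$. Moreover, $\sup_kI^k_x(\zeta)\ge I_x(\zeta')$ whenever $0<\zeta'<\zeta$.
\end{lem}

\begin{proof}
Convexity is inherited from $\sigma$. For finiteness, take $t<b$ with $t|x|_1>\zeta$ and mollify the function $t(|x|_1-|y-x|_1)_+$.

For the last claim, suppose $J=\sup_kI_x^k(\zeta)<\infty$, and fix $\delta>0$. For each $k$, choose a competitor $F$ on $U_k$ with energy at most $J+\delta$. After adding a constant and truncating, we have $0=F(0)\le F\le F(x)=\zeta$. It suffices to construct, for some $k$, a continuous compactly supported $\tilde F\in W^{1,1}(\R^d)$ with
\[
\tilde F(x)-\tilde F(0)>\zeta',\qquad \int\sigma(\nabla\tilde F)\le J+2\delta .
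\]
Indeed, mollifications of $\tilde F$ converge uniformly and, by Jensen's inequality, have no larger energy.

\emph{Case 1: $\varliminf_{s\downarrow0}\phi(s)/s^d=0$.} Fix $\theta\in(\zeta'/\zeta,1)$. Let $\chi(y)=\min\{1,(2-2|y|_\infty/k)_+\}$ and $\tilde F=\theta\chi F$. By Lemma~\ref{lem:convex},
\[
\sigma(\nabla\tilde F)\le\theta\sigma(\chi\nabla F)+(1-\theta)\sigma\Big(\frac{\theta F\nabla\chi}{1-\theta}\Big)\le\sigma(\nabla F)+\phi\Big(\frac{2\zeta}{(1-\theta)k}\Big).
\]
The integral of the last term over $U_k$ tends to zero along a subsequence of $k$, as required.

\emph{Case 2: $\varliminf_{s\downarrow0}\phi(s)/s^d>0$.} By Lemma~\ref{lem:convex}, $\phi(s)\ge cs^d$ for all $s\ge0$. Hence $\int_{U_k}|\nabla F|^d$ is bounded uniformly in $k$. Let $\Sigma_\rho=\{y\in\R^d:|y|_\infty=\rho\}$. Morrey's inequality on its $(d-1)$-dimensional faces gives $(\osc_{\Sigma_\rho}F)^d\le C\rho\int_{\Sigma_\rho}|\nabla F|^d$ for a.e.\ $\rho<k$. Thus
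\[
\int_{|x|_\infty}^k(\osc_{\Sigma_\rho}F)^d\,\frac{\dd\rho}\rho\le C .
\]
Fix $0<\e<\zeta-\zeta'$. For large $k$, there are $\rho>|x|_\infty$ and $a\in\R$ with $F(\Sigma_\rho)\subset[a,a+\e]$. Take $\tilde F=(F-a-\e)_+-(a-F)_+$ inside $\Sigma_\rho$, and $\tilde F=0$ outside.
\end{proof}

\subsection{The discrete capacity}

\begin{proof}[Proof of Theorem~\ref{thm:C}(i)]
Multiplying every $\rho_k$ by $j\in\N$ shows that $S(ju)\le j^dS(u)$. Also $\lambda(u/2)\le\Lambda(u)\le\lambda(u)$. So the first claim follows once we show $\lambda\asymp S$.

Let $(\rho_k)$ be optimal for $S(2u)$. Put $s_j=\max\{2^k:\rho_k\ge j\}$, with $\max\emptyset=0$, and $g(y)=\sum_{j>|y|_\infty}s_j$. Then $g(0)\ge\frac12\sum_k2^k\rho_k\ge u$, and the edges with increment $2^k$ lie in $D_{\rho_k}$. Hence $\lambda(u)\le CS(2u)\le CS(u)$.

Conversely, let $g$ be a competitor for $\lambda(u)$. Apply \eqref{dyadic} with $k_0=0$ on a large cube. Set $\rho_0=\lceil N(0)^{1/d}\rceil$, and $\rho_k=\lceil N_k^{1/d}\rceil$ for $k\ge1$. Then $u\le C\sum_k2^k\rho_k$ and $\sum_k\Psi(2^k)\rho_k^d\le C\En(g)$. Hence $S(u)\le C\lambda(u)$.

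Since $\Psi(t)\to\infty$, we have $S(u)\to\infty$. Finally, fix $K$ and let $M_K=\sum_{k\le K}m_k$. Choosing $\rho_k=\lceil um_k2^{-k}/M_K\rceil$ for $k\le K$, and $\rho_k=0$ otherwise, gives $\varlimsup_uS(u)/u^d\le M_K^{1-d}$. This tends to zero as $K\to\infty$.
\end{proof}

We now choose the radius that is used in both halves of Theorem~\ref{thm:B}. Suppose $H(\infty)=\infty$. Given $\xi',\eta>0$, set
\begin{equation}\label{scales}
E_n=\Lambda(\xi'n),\qquad R=\lceil\eta E_n^{1/d}\rceil,\qquad t_n=n/R .
\end{equation}
By Theorem~\ref{thm:C}(i), $R\to\infty$ and $t_n\to\infty$. Let $\Phi(s)=\max\{s,s^{d-1/2}\}$.

\begin{lem}\label{lem:sphere}
Fix $\zeta,A,\e>0$. The following hold for $n$ large.
\begin{enumerate}
\item[(a)] $\Psi(t)\ge A\,\Phi(t/t_n)$ for all $0\le t\le\zeta n$.
\item[(b)] If $f:D_{2R}\to[0,\zeta n]$ satisfies $\En(f)\le2E_n$, then $\osc_{\partial D_i}f\le\e n$ for some $R<i\le2R$.
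\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $0<t\le\zeta n$ and $s=t/t_n$. The test function $(\xi'n-t|y|_\infty)_+$ shows that $E_n\le C\Psi(t)(n/t)^d$. Since $R^d\le CE_n$, we get $\Psi(t)\ge cs^d$. This proves (a) for $s\ge s_1$, where $s_1$ is a large constant. For $s\le s_0$, where $s_0$ is a small constant, use $\Psi(t)\ge1$. For $s_0\le s\le s_1$, use $\Psi(t)\ge\Psi(s_0t_n)\to\infty$.

(b) By (a), $\sum_e\Phi(|\nabla f(e)|/t_n)\le\delta_nR^d$, where $\delta_n\to0$ does not depend on $f$. So, for some $R<i\le2R$, the edges of $\partial D_i$ contribute at most $\delta_nR^{d-1}$ to this sum. On each face of $\partial D_i$, we then have $N(st_n)\le R^{d-1}\min\{C,\delta_n/\Phi(s)\}$. The sphere is a connected union of $2d$ faces, so Lemma~\ref{lem:osc} with $m=d-1$ gives
\[
\osc_{\partial D_i}f\le Ct_nR\int_0^\infty\min\Big\{C,\frac{\delta_n}{\Phi(s)}\Big\}^{\frac1{d-1}}\dd s .
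\]
Here $t_nR=n$, and the integral tends to zero by dominated convergence.
\end{proof}

\section{The lower bounds}
In this section and the next, ``lower'' and ``upper'' refer to bounds on the probability.

\subsection{Proof of the lower bound in Theorem~\ref{thm:A}}
Let $F\in C_c^\infty(\R^d)$ have finite energy and satisfy $F(x)-F(0)>\zeta$. Replacing $F$ by $\theta F$ with $\theta<1$ close to $1$ does not increase the energy. So we may assume $\sup|\nabla F|_\infty<t<b$ for some $t$.

Let $F_h$ be the piecewise affine interpolation of $F$ on the standard triangulation of mesh $h$. Then $F_h\to F$ and $\nabla F_h\to\nabla F$ uniformly, and the supports stay bounded. For small $h$, we have $|\nabla F_h|_\infty\le t$ and $F_h(x)-F_h(0)>\zeta$.

Fix such an $h$ and fix $L$. Apply Lemma~\ref{lem:glue} on $\Z^d$ with $G=nF_h(\cdot/n)$. The function $G$ is affine on all but $O(n^{d-1})$ tiles, so the total cost is $n^d\int\sigma_L(\nabla F_h)+O(n^{d-1})$. When the function $f$ of that lemma exists and $n$ is large,
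\[
\rmT(0,z)\ge G(z)-G(0)-2dtL>\zeta n .
\]
Therefore
\[
\varliminf_{n\to\infty}n^{-d}\log\P(\rmT(0,z)>\zeta n)\ge-\int\sigma_L(\nabla F_h).
\]
Let $L\to\infty$ along factorials, and then let $h\to0$, using \eqref{factorial} and the continuity of $\sigma$. Optimizing over $F$ gives the bound $-I_x(\zeta')$ for every $\zeta'>\zeta$. By Lemma~\ref{lem:cutoff}, we may let $\zeta'\downarrow\zeta$. \qed

\subsection{Proof of the lower bound in Theorem~\ref{thm:B}}
Use \eqref{scales} with $\xi'=\xi_+$ and $\eta=1$, and let $\e=(\xi_+-\xi)/6$. Choose $a_1,a_2\ge0$ with $a_1+a_2=\xi_+n$, and finitely supported functions $g_j:\Z^d\to[0,a_j]$ with
\[
g_j(0)=a_j,\qquad \En(g_1)+\En(g_2)\le E_n+1 .
\]

We first localize $g_j$. By Lemma~\ref{lem:sphere}(b), its oscillation is at most $\e n$ on some sphere $\partial D_{i_j}$ with $R<i_j\le2R$. By Lemma~\ref{lem:sphere}(a),
\[
\sum_e|\nabla g_j(e)|=o(t_nR^d)=o(nR^{d-1}).
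\]
Consider the $(2R+1)^{d-1}$ disjoint half-lines in direction $\mathbf e_1$ that start from $\{y\in D_R:y_1=0\}$. Along one of them, the total variation of $g_j$ is at most $\e n$. This half-line meets $\partial D_{i_j}$, and $g_j$ eventually vanishes along it. Hence $g_j\le2\e n$ on $\partial D_{i_j}$.

Let $\mathcal B$ be the event that $g_1$ is admissible on $D_{2R}$ and $g_2(\cdot-z)$ is admissible on $D_{2R}(z)$. These boxes are disjoint for large $n$, so $\P(\mathcal B)\ge e^{-E_n-1}$.

Let $\rmT^K$ denote the passage time for the weights $\tau_e\wedge K$. By \eqref{LLN} and \eqref{trunc}, we can fix $K$ so that the event $\mathcal B'=\{\rmT^K(0,z)\ge(\mu-\e)n\}$ has probability at least $1/2$ for large $n$.

Split a path from $0$ to $z$ at its first visit to $\partial D_{i_1}$ and at its last visit to $\partial D_{i_2}(z)$. On $\mathcal B\cap\mathcal B'$, the three pieces have passage times at least
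\[
a_1-2\e n,\qquad(\mu-\e)n-4dKR,\qquad a_2-2\e n .
\]
Since $R=o(n)$, the sum exceeds $(\mu+\xi)n$ for large $n$. By Harris' inequality, $\P(\mathcal B\cap\mathcal B')\ge\frac12e^{-E_n-1}\ge e^{-E_n-2}$. \qed

\section{The upper bounds}

\subsection{Proof of the upper bound in Theorem~\ref{thm:A}}
We first bound the probability that an admissible function follows a given profile.

\begin{lem}\label{lem:local}
Let $F\in C(U_k)\cap W^{1,1}(U_k)$ satisfy $|\nabla F|_\infty<b$ a.e., and let $J<\int_{U_k}\sigma(\nabla F)$. There is $\rho>0$ such that, for large $n$,
\[
\P\Big(\exists f\text{ admissible on }D_{kn}:\ \max_v|f(v)-nF(v/n)|\le\rho n\Big)\le e^{-Jn^d}.
\]
\end{lem}

\begin{proof}
Choose $t_0<b$ and $\delta>0$ such that $\int_{\{|\nabla F|_\infty<t_0\}}\sigma(\nabla F)>J+\delta|U_k|$. Let $\eta$ be given by Lemma~\ref{lem:free}.

Divide $U_k$ into dyadic cubes $B$ of side $h$. Let $p_B$ be the average of $\nabla F$ on $B$, and let $\ell_B$ be the affine function with slope $p_B$ and the same average on $B$ as $F$. Call $B$ \emph{regular} if
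\[
|p_B|_\infty\le t_0\qquad\text{and}\qquad\int_B|F-\ell_B|\le\tfrac\eta2h^{d+1}.
\]
Poincar\'e's inequality gives $\int_B|F-\ell_B|\le Ch\int_B|\nabla F-p_B|$. By Lebesgue's differentiation theorem, for a.e.\ $y$ with $|\nabla F(y)|_\infty<t_0$, the cube $B\ni y$ is regular for small $h$, and $p_B\to\nabla F(y)$. By Fatou's lemma and the continuity of $\sigma$, we can fix $h$ such that
\begin{equation}\label{regular}
\sum_{B\text{ regular}}h^d(\sigma(p_B)-\delta)>J .
\end{equation}

Take $\rho=\eta h/4$ and $L=\lfloor hn\rfloor-3$. For each regular $B$, place a translate $Q_B$ of $Q_L$ in the interior of $nB$. Since $F$ is continuous, any $f$ as in the statement satisfies, for large $n$,
\[
\sum_{v\in Q_B}|f(v)-n\ell_B(v/n)|\le\Big(\frac\eta4+\frac\eta2+o(1)\Big)(hn)^{d+1}\le\eta L^{d+1}.
\]
Adding a constant to $f$ preserves admissibility, so Lemma~\ref{lem:free} applies to each $Q_B$. These boxes are disjoint. Independence and \eqref{regular} give the claim.
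\end{proof}

Fix $\theta<1$, an integer $k>|x|_\infty$, and $J<I_x^k(\theta\zeta)$. By \eqref{budget}, there is $M$ such that $\P(Z(D_{kn})>Mn^d)\le e^{-Jn^d}$ for all $n$. Consider the functions $f$ on $D_{kn}$ with
\[
f(0)=0,\qquad f(z)\ge\theta\zeta n,\qquad\max_e|\nabla f(e)|\le\theta b,\qquad\En(f)\le Mn^d .
\]
Let $\mathcal F_n\subset C(U_k)$ be the deterministic set of multilinear interpolations of the rescaled functions $v/n\mapsto f(v)/n$. On the event $\{\rmT(0,z)\ge\zeta n,\ Z(D_{kn})\le Mn^d\}$, the admissible function $\theta\rmT(0,\cdot)$ a.s.\ gives an element of $\mathcal F_n$.

By Lemma~\ref{lem:modulus}, every sequence $F_j\in\mathcal F_{n_j}$ with $n_j\to\infty$ has a uniformly convergent subsequence. Let $\mathcal K$ be the set of all limits obtained in this way. It is closed, and its elements vanish at $0$ and share a modulus of continuity. So it is compact.

Since $t^d\le\Psi(t)+C$, the gradients of the elements of $\mathcal F_n$ are bounded in $L^d(U_k)$. Thus every $F\in\mathcal K$ belongs to $W^{1,d}(U_k)$, and satisfies $|\nabla F|_\infty<b$ a.e.\ and $F(x)-F(0)\ge\theta\zeta$. In particular, $\int_{U_k}\sigma(\nabla F)>J$, so Lemma~\ref{lem:local} provides a radius $\rho(F)$.

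Finitely many open balls of $C(U_k)$, with centers $F\in\mathcal K$ and radii $\rho(F)$, cover $\mathcal K$. By the definition of $\mathcal K$, they also cover $\mathcal F_n$ for large $n$. A union bound gives
\[
\varlimsup_{n\to\infty}n^{-d}\log\P(\rmT(0,z)\ge\zeta n)\le-J .
\]
Let $J\uparrow I_x^k(\theta\zeta)$ and take the supremum over $k$. By Lemma~\ref{lem:cutoff}, letting $\theta\uparrow1$ yields the bound $-I_x(\zeta)$. \qed

\subsection{Crossing the bulk, and positivity of the rate function}
The following lemma holds for every law.

\begin{lem}\label{lem:bulk}
There is $C_0=C_0(d,x)$ with the following property. Let $\e>0$ and $K\ge1$. There is $c>0$ such that, for large $n$ and every integer $1\le R\le n$, one can find:
\begin{itemize}
\item deterministic numbers $\pi_e\ge0$, finitely many of them nonzero, such that $\pi_e\le C_0R^{1-d}$ and $\sum_e\pi_e\le C_0n$;
\item an event $\mathcal G$ with $\P(\mathcal G^c)\le e^{-cnR^{d-1}}$, on which every admissible $f$ on $\Z^d$ has a path $\gamma$ from $D_R$ to $D_R(z)$ with
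\[
\sum_{e\in\gamma}|\nabla f(e)|\le(\mu+\e)n+\sum_e\pi_e|\nabla f(e)|\ind_{\{\tau_e>K\}}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\delta>0$. By \eqref{LLN}, we can choose $L\ge1/\delta$ with $y_L:=\lfloor Lx\rfloor\ne0$, and then $W$, such that
\[
\P\big(\rmT_{D_W}(0,y_L)>(\mu+\delta)L\big)\le\delta .
\]
Call $v\in\Z^d$ \emph{bad} if $\rmT_{D_W(v)}(v,v+y_L)>(\mu+\delta)L$, and \emph{good} otherwise.

Let $J=\lfloor n/L\rfloor$. Let $\Gamma$ be a deterministic path that visits $0,y_L,\dots,Jy_L,z$ in this order, following $\ell^1$-geodesics. For large $n$, its last piece has length at most $2dn/L$. Define $\pi_e$ as the mean number of times that $y+\Gamma$ uses $e$, for $y$ uniform in $D_R$. The path $\Gamma$ is the union of two $\ell^1$-geodesics, so it has at most $C(d)R$ edges in any box of side $2R+2$. Its length is at most $(|x|_1+3d)n$. This gives both bounds on $(\pi_e)$.

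Let $\mathcal G$ be the event that $y+jy_L$ is bad for at most a fraction $2\delta$ of the pairs $(y,j)\in D_R\times\{0,\dots,J-1\}$. The box $D_W(y+jy_L)$ meets at most $C(W)R$ of the boxes attached to other pairs. Hence the $J|D_R|$ indicators split into at most $C(W)R+1$ families of independent variables. H\"older's inequality across the families and Hoeffding's lemma within each one, as in \cite{Jan}, give
\[
\P(\mathcal G^c)\le\exp\Big(-\frac{2\delta^2J|D_R|}{C(W)R+1}\Big)\le e^{-cnR^{d-1}}.
\]

For $y\in D_R$, modify $y+\Gamma$ as follows. Whenever $y+jy_L$ is good, replace the piece that starts there by a path with the same endpoints and passage time at most $(\mu+\delta)L$. On the remaining pieces, use $|\nabla f(e)|\le K+|\nabla f(e)|\ind_{\{\tau_e>K\}}$. On $\mathcal G$, the average over $y$ of the total variation of $f$ along these paths is at most
\[
(\mu+\delta)n+K(2\delta J|y_L|_1+2d\delta n)+\sum_e\pi_e|\nabla f(e)|\ind_{\{\tau_e>K\}}.
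\]
Since $J|y_L|_1\le(|x|_1+d)n$, it remains to take $\delta$ small in terms of $\e/K$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
By \eqref{LLN} and continuity, $I_x(\zeta)=0$ for $\zeta\le\mu$. Now let $\zeta>\mu+4\e$ with $\e>0$.

By \eqref{budget}, for some $M$ we have $Z(D_n\cup D_n(z))\le Mn^d$ with probability at least $1-e^{-n^d}$. By Lemma~\ref{lem:modulus}, there is $\delta\in(0,1)$ such that, on this event and with $R=\lfloor\delta n\rfloor$, the function $f=\rmT(0,\cdot)$ has oscillation at most $\e n$ on both $D_R$ and $D_R(z)$.

Let $Y_e=\tau_e\ind_{\{\tau_e>K\}}$, with $K$ so large that $C_0(\E e^{Y_e}-1)\le\e/2$. Take $(\pi_e)$ and $\mathcal G$ from Lemma~\ref{lem:bulk}, and let $\theta=R^{d-1}/C_0$. Since $\theta\pi_e\le1$, convexity gives $\E e^{\theta\pi_eY_e}\le1+\theta\pi_e(\E e^{Y_e}-1)$. Therefore
\[
\P\Big(\sum_e\pi_eY_e>\e n\Big)\le e^{-\theta\e n/2}\le e^{-cn^d}.
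\]
Outside these exceptional events and $\mathcal G^c$, we have $\rmT(0,z)\le(\mu+4\e)n$. Hence $I_x(\zeta)>0$.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:B}}
Set $\zeta=\mu+\xi$ and $\e=(\xi-\xi_-)/4$. Use \eqref{scales} with $\xi'=\xi_-$ and a fixed $\eta>0$.

Call two edges \emph{adjacent} if they lie on a common unit square. Each edge has $\Delta=6(d-1)$ adjacent edges, and belongs to at most $\Delta^{2m}$ connected sets of $m$ edges. Let
\[
\nu(K)=\E\big[e^{\Psi(\tau_e)/2};\ \tau_e>K\big],
\]
which tends to zero as $K\to\infty$. Fix $K_0\ge1$ with $\Delta^2\nu(K_0)\le1/4$. An edge is \emph{heavy} if $\tau_e>K_0$, and a \emph{cluster} is a connected component of heavy edges. All clusters are a.s.\ finite.

A finite connected set $\cC$ of edges is \emph{separating} if every path from $0$ to $z$ uses one of its edges. For $e\in\cC$, put
\[
w_e^{\cC}=\begin{cases}\min\{\tau_e,\zeta n\}&\text{if $\cC$ is separating},\\ \min\{\tau_e,\zeta n,\Delta K_0|\cC|\}&\text{otherwise}.\end{cases}
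\]

\begin{lem}\label{lem:potential}
On $\{\rmT(0,z)\ge\zeta n\}$, there is an admissible $f:\Z^d\to[0,\zeta n]$ with $f(0)=0$ and $f(z)=\zeta n$, such that $|\nabla f(e)|\le w_e^{\cC}$ for every cluster $\cC$ and every $e\in\cC$.
\end{lem}

\begin{proof}
For $0<s\le\zeta n$, let $V_s$ be the connected component of $z$ in the set $\{\rmT(0,\cdot)\ge s\}$. These sets decrease with $s$. The complement of $V_s$ is also connected, because $\{\rmT(0,\cdot)<s\}$ is connected and each other component of $\{\rmT(0,\cdot)\ge s\}$ has a neighbor in it.

Let $f(v)=\sup\{s:v\in V_s\}$, with $\sup\emptyset=0$. Then $f(0)=0$ and $f(z)=\zeta n$. If $v\in V_s$, $e=\langle v,v'\rangle$ and $\tau_e<s$, then $v'\in V_{s-\tau_e}$. So $f$ is admissible.

Let $\Pi_s$ be the set of edges between $V_s$ and its complement. This set is connected, by the following parity argument from \cite{Tim}. Suppose that $\Pi_s$ is the disjoint union of two nonempty sets $\Pi'$ and $\Pi''$, with no unit square meeting both. Each unit square has an even number of edges in $\Pi_s$, hence also in $\Pi'$. Unit squares generate all cycles modulo $2$, so every cycle has an even number of edges in $\Pi'$. However, we can join an edge of $\Pi'$ to an edge of $\Pi''$ once inside $V_s$ and once inside its complement. This gives a cycle with exactly one edge in $\Pi'$, a contradiction.

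It remains to consider an edge $e$ in a non-separating cluster $\cC$. Let $s$ lie strictly between the values of $f$ at the ends of $e$, so that $e\in\Pi_s$. Every path from $0$ to $z$ meets $\Pi_s$, so $\Pi_s\not\subset\cC$. Since $\Pi_s$ is connected, it contains an edge $e'\notin\cC$ adjacent to $\cC$, and $\tau_{e'}\le K_0$. The number $s$ belongs to the closed interval spanned by the values of $f$ on $e'$, which has length at most $K_0$. There are at most $\Delta|\cC|$ possible edges $e'$. Hence $|\nabla f(e)|\le\Delta K_0|\cC|$.
\end{proof}

Fix $K\ge K_0$ such that $2\Delta^3K_0C_0\nu(K)\le\e/2$. Take $(\pi_e)$ and $\mathcal G$ from Lemma~\ref{lem:bulk} with these $\e$, $K$ and $R$. Define
\[
X_{\cC}=\sum_{e\in\cC}\pi_ew_e^{\cC}\ind_{\{\tau_e>K\}},\qquad X=\sum_{\cC\text{ cluster}}X_{\cC}.
\]

\begin{lem}\label{lem:heavy}
For $n$ large, $\P(X>\e n)\le e^{-E_n}$.
\end{lem}

\begin{proof}
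Let $\theta=4R^d/(\e\eta^dn)$. Then $\theta\pi_e\le C/t_n$. By Lemma~\ref{lem:sphere}(a), for large $n$ and every finite connected $\cC$,
\begin{equation}\label{half}
\theta X_{\cC}\le\tfrac12\sum_{e\in\cC}\Psi(\tau_e).
\end{equation}
Put $Y_{\cC}=(e^{\theta X_{\cC}}-1)\ind_{\{\text{all edges of }\cC\text{ are heavy}\}}$. This variable is nonnegative and depends only on the weights in $\cC$. Expanding the product $e^{\theta X}=\prod_{\cC\text{ cluster}}(1+Y_{\cC})$, we bound it by the sum of $\prod_iY_{\cC_i}$ over all finite families $\{\cC_i\}$ of disjoint finite connected sets. By independence,
\[
\E e^{\theta X}\le\exp\Big(\sum_{\cC}\E Y_{\cC}\Big),
\]
where the sum runs over all finite connected sets.

A separating set of $m$ edges cuts some $v\in\{0,z\}$ off from infinity. It therefore contains an edge of each of the two half-lines from $v$ in the directions $\pm\mathbf e_1$. Being connected, it contains one of the first $m$ edges of the positive half-line. So there are at most $2m\Delta^{2m}$ such sets. By \eqref{half}, each has $\E Y_{\cC}\le\nu(K_0)^m$. Their total contribution is at most $\sum_m2m4^{-m}\le1$.

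For a non-separating $\cC$, the inequality $e^s-1\le se^s$ and \eqref{half} give
\[
\E Y_{\cC}\le\theta\Delta K_0|\cC|\,\nu(K)\,\nu(K_0)^{|\cC|-1}\sum_{e\in\cC}\pi_e .
\]
The total contribution of these sets is at most
\[
\theta\Delta^3K_0\nu(K)\,C_0n\sum_{m\ge1}m4^{1-m}\le\theta\e n/2 .
\]
Thus $\P(X>\e n)\le e^{1-\theta\e n/2}\le e^{1-2E_n}$, which proves the lemma.
\end{proof}

Let $Z=Z(D_{2R})+Z(D_{2R}(z))$. We claim that, for large $n$ and up to a null set,
\begin{equation}\label{inclusion}
\{\rmT(0,z)\ge\zeta n\}\subset\mathcal G^c\cup\{X>\e n\}\cup\{Z\ge E_n\}.
\end{equation}
Suppose that the event on the left occurs and that none of those on the right does. Take $f$ from Lemma~\ref{lem:potential}. By Lemma~\ref{lem:sphere}(b), there are spheres $\Sigma=\partial D_i$ and $\Sigma'=\partial D_{i'}(z)$, with $R<i,i'\le2R$, on each of which $f$ has oscillation at most $\e n$. By Lemma~\ref{lem:bulk}, the total variation of $f$ is at most $(\mu+2\e)n$ along some path from $D_R$ to $D_R(z)$. This path meets both spheres. Setting $a=\min_\Sigma f$ and $a'=\zeta n-\max_{\Sigma'}f$, we obtain $a,a'\ge0$ and
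\[
a+a'\ge\zeta n-(\mu+4\e)n=\xi_-n .
\]
The function equal to $(a-f)_+$ on $D_i$ and to zero elsewhere vanishes on $\Sigma$. It is therefore a competitor for $\lambda(a)$ with energy at most $Z(D_{2R})$. In the same way, $(f-\max_{\Sigma'}f)_+$ on $D_{i'}(z)$ shows that $\lambda(a')\le Z(D_{2R}(z))$. Hence
\[
E_n=\Lambda(\xi_-n)\le\lambda(a)+\lambda(a')\le Z,
\]
a contradiction. This proves \eqref{inclusion}.

Since $nR^{d-1}=t_nR^d$ and $t_n\to\infty$, we have $\P(\mathcal G^c)\le e^{-E_n}$ for large $n$. Combining \eqref{inclusion}, Lemma~\ref{lem:heavy} and \eqref{budget}, we find that for each $\beta\in(0,1)$,
\[
\varliminf_{n\to\infty}\frac{-\log\P(\rmT(0,z)\ge\zeta n)}{\Lambda(\xi_-n)}\ge1-\beta-C(d)\,\eta^d\log(e/\beta).
\]
Letting $\eta\to0$ and then $\beta\to0$ completes the proof. \qed

\section{Proof of Theorem~\ref{thm:C} and Corollary~\ref{cor}}
Part (i) was proved in Section 2. We use standard properties of a regularly varying function $U$ with index $r$; see \cite[Chapter 1]{BGT}. The convergence $U(st)/U(t)\to s^r$ is locally uniform in $s>0$. For every $\delta>0$, Potter's bounds state that $\frac12s^{r-\delta}\le U(st)/U(t)\le2s^{r+\delta}$ for all $s\ge1$ and all large $t$.

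\subsection{The case $r<d$}
Testing with $ug$, where $g$ is fixed, gives $\varlimsup\lambda(u)/\Psi(u)\le\lambda_{d,r}$.

For the converse, take finitely supported $g_u:\Z^d\to[0,1]$ with $g_u(0)=1$ and $\En(ug_u)\le\lambda(u)+1$. Fix $s\in(\max\{r,1\},d)$. Potter's bounds and $\Psi\ge1$ on $(0,\infty)$ imply that $\Psi(ut)\ge c\,t^s\Psi(u)$ for all $t\in[0,1]$ and large $u$. So $\nabla g_u$ is bounded in $\ell^s$. By the discrete Sobolev inequality, $g_u$ is bounded in $\ell^{ds/(d-s)}$.

Take a sequence realizing $\varliminf\lambda(u)/\Psi(u)$ along which $g_u$ converges pointwise. The limit $g$ has $g(0)=1$ and tends to zero at infinity. By Fatou's lemma,
\[
\varliminf_{u\to\infty}\frac{\lambda(u)}{\Psi(u)}\ge\sum_{e:\,|\nabla g(e)|>0}|\nabla g(e)|^r\ge(1-\delta)^r\lambda_{d,r}
\]
for every $\delta\in(0,1)$, because $(g-\delta)_+/(1-\delta)$ is finitely supported.

If $r\le1$, then for any competitor in the definition of $\lambda_{d,r}$, each of the $2d$ coordinate half-lines contributes at least $1$, by subadditivity of $t^r$. The function $\ind_{\{0\}}$ attains $2d$. This proves (ii).

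\subsection{The case $r=d$}
Let $q=d/(d-1)$. The radial profile and the flow below adapt those used for $\Psi(t)=t^d$ in \cite{CNS}.

\emph{The profile.} The integrand of $H$ is regularly varying with index $-1$. It is therefore asymptotic to a continuous strictly decreasing function $\varrho:[1,\infty)\to(0,\infty)$. By Karamata's theorem, $H$ is slowly varying and $t\varrho(t)=o(H(t))$. For large $a$, put
\[
v_a(s)=\varrho^{-1}(s/a)\ \text{ for }0<s\le a\varrho(1),\qquad v_a(s)=0\ \text{ for }s>a\varrho(1).
\]
Let $\bar v=v_a(1)$, so that $a\varrho(\bar v)=1$, and let
\[
h_a=\int_1^\infty v_a(s)\dd s=a\int_1^{\bar v}\varrho(t)\dd t+a\varrho(1)-\bar v .
\]
We have $\bar v=a\bar v\varrho(\bar v)=o(aH(\bar v))$. Hence $h_a\sim aH(\bar v)$ and $a+\bar v=o(h_a)$. Potter's bounds give
\[
\int_{\bar v}^{h_a}\varrho(t)\dd t\le4\varrho(\bar v)\sqrt{\bar vh_a}=o(h_a/a),
\]
so that $h_a\sim aH(h_a)$. The function $a\mapsto h_a$ is continuous and tends to infinity. It thus suffices to prove
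\begin{equation}\label{goal}
\lambda(h_a)\sim\kappa_d\,a^{d-1}h_a .
\end{equation}

For $y\in\Z^d\setminus\{0\}$, write $s=|y|_q$ and $\omega_i=|y_i|/s$, so that $\sum_i\omega_i^q=1$. Given $M$, call $y$ and the edges $\langle y,y+\mathbf e_i\rangle$ \emph{central} if $M\le s\le a/M$. Below, $o(1)$ refers to the limit $a\to\infty$ followed by $M\to\infty$, and is uniform over central $y$. By the definition of $\varrho$ and regular variation of $\varrho^{-1}$ at zero, central points satisfy
\[
\Psi(v_a(s))=(1+o(1))\,v_a(s)(a/s)^{d-1},\qquad v_a(s\pm d)=(1+o(1))\,v_a(s).
\]
Since $\mathrm{Leb}\{|y|_q\le s\}=\kappa_ds^d/d$, comparison with an integral gives
\begin{equation}\label{central}
\sum_{y\text{ central}}\Psi(v_a(|y|_q))=(\kappa_d+o(1))\,a^{d-1}h_a .
\end{equation}
Here we used that $s\le M$ and $s\ge a/M$ contribute only $O_M(\bar v+a)$ to $h_a$.

\emph{Upper bound.} Let $g(y)=\int_{|y|_q\vee1}^\infty v_a$. It is finitely supported and $g(0)=h_a$. For a central edge $e=\langle y,y+\mathbf e_i\rangle$, we have $|\nabla g(e)|\le(\omega_i^{q-1}+o(1))v_a(s)$. Since $d(q-1)=q$,
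\[
\Psi(|\nabla g(e)|)\le(\omega_i^q+o(1))\Psi(v_a(s)).
\]
The $O_M(1)$ edges with $s<M$ cost $O_M(\Psi(\bar v))=O_M(a^{d-1}\bar v)$. The edges with $s>a/M$ cost $O_M(a^d)$. Both amounts are negligible, so \eqref{central} gives the upper bound in \eqref{goal}.

\emph{Lower bound.} The field $y/|y|_q^d$ is divergence-free outside the origin, and its total outward flux is $\kappa_d$. Let $\vartheta_e$ be the absolute value of its flux through the unit face dual to $e$. Summation by parts gives $\kappa_d\,g(0)\le\sum_e\vartheta_e|\nabla g(e)|$ for every finitely supported $g$. If $g(0)\ge h_a$, it follows that
\begin{equation}\label{young}
d\kappa_d\,a^{d-1}h_a-\En(g)\le\sum_e\ \sup_{t\ge0}\big\{d\,a^{d-1}\vartheta_e\,t-\Psi(t)\big\}.
\end{equation}
We have $\vartheta_e\le C(1+s)^{1-d}$ for all edges, and $\vartheta_e=(\omega_i+o(1))s^{1-d}$ for central ones.

For a central edge, put $t=w\,v_a(s)$ and divide the expression in braces by $\Psi(v_a(s))$. For bounded $w$, the result is
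\[
d\omega_iw-w^d+o(1)\le(d-1)\omega_i^q+o(1).
\]
For $w$ larger than a constant, it is negative by Potter's bounds. By \eqref{central}, the central edges contribute at most $((d-1)\kappa_d+o(1))a^{d-1}h_a$ to \eqref{young}.

For $s<M$, the supremum is $O(a^{d-1}\bar v)$, because $\Psi(t)/t$ exceeds any given multiple of $a^{d-1}$ once $t/\bar v$ is large. For $s>a/M$, the supremum is $O_M(1)$. It vanishes when $s\ge Ca$, since $\inf_{t>0}\Psi(t)/t>0$. These edges contribute $O_M(a^{d-1}\bar v+a^d)$ in total. Therefore $\En(g)\ge(\kappa_d-o(1))a^{d-1}h_a$. This proves \eqref{goal} and (iii).

\subsection{The case $r>d$}
Let $0<\alpha'<\alpha<\alpha''$. Then
\[
\alpha'|p|_r^r-C\le\sigma(p)\le\alpha''|p|_r^r+C .
\]
For the right inequality, require every edge of $Q_L$ in direction $\mathbf e_i$ to have weight at least $|p_i|$, and let $L\to\infty$. For the left one, note that $A_L(p)$ forces $\sum_{e\subset Q_L}\tau_e^r\ge L(L+1)^{d-1}|p|_r^r$, and use $\E e^{\alpha'\tau_e^r}<\infty$.

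Testing \eqref{defI} with $uF$, where $F$ is fixed, gives the upper bound in (iv). Restricting the integral in \eqref{defI} to $U_k$ gives
\[
\varliminf_{u\to\infty}\frac{I_x(u)}{u^r}\ge\alpha'\inf\Big\{\int_{U_k}|\nabla F|_r^r\ \Big|\ F\in C_c^\infty(\R^d),\ F(x)-F(0)\ge1\Big\}.
\]
Since $r>d$, Case 1 in the proof of Lemma~\ref{lem:cutoff} applies with $|p|_r^r$ in place of $\sigma(p)$. It shows that the last infimum tends to the one in (iv) as $k\to\infty$. This proves (iv). \qed

\subsection{Proof of Corollary~\ref{cor}}
If $r>d$, or if $r=d$ and $H(\infty)<\infty$, apply Theorem~\ref{thm:A}; here $b=\infty$. In the other cases $H(\infty)=\infty$, and Theorem~\ref{thm:C} shows that the nondecreasing function $\lambda$ is regularly varying with index $r$. We have
\[
\inf_{0\le s\le1/2}\big\{s^r\ind_{\{s>0\}}+(1-s)^r\big\}=\min\{1,2^{1-r}\},
\]
and the infimum is attained at $s=0$ or at $s=1/2$. Hence $\Lambda(u)\sim\min\{1,2^{1-r}\}\lambda(u)$. Apply Theorem~\ref{thm:B} and let $\xi_\pm\to\xi$. \qed

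\end{document}
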